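\documentclass[11pt]{article}
\usepackage[left=3cm,right=3cm,top=2.5cm,bottom=2.5cm]{geometry}
\usepackage{amsmath,amssymb,amsthm,enumitem,hyperref}
\setlist[enumerate,1]{label=\roman*)}

\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}[lemma]{Proposition}
\newtheorem{theorem}[lemma]{Theorem}
\newtheorem{corollary}[lemma]{Corollary}
\theoremstyle{definition}
\newtheorem{example}[lemma]{Example}
\newtheorem{definition}[lemma]{Definition}
\newtheorem{remark}[lemma]{Remark}

\newcommand{\R}{\mathbb R}
\newcommand{\eps}{\varepsilon}
\newcommand{\SDiff}{\mathrm{SDiff}}
\newcommand{\Div}{\operatorname{div}}
\newcommand{\supp}{\operatorname{supp}}
\newcommand{\cc}{\mathfrak c}
\newcommand{\orb}{\mathcal O}

\begin{document}

\title{Steady 2D Euler flows with arbitrary topology of streamlines}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Arnold's Dirichlet problem asks for the function of least Dirichlet integral among those obtained from a given one by area-preserving diffeomorphisms. We prove that for every smooth planar domain and every simple Morse function, with any number of saddles, the minimum over the closure of the orbit is attained by a Lipschitz function. It follows that every measured Reeb graph compatible with the domain describes the streamlines of a steady ideal flow in the Euclidean metric, with bounded velocity and continuous pressure. The velocity of this flow can be discontinuous, even if the initial function has a single critical point. The proof rests on a Poincar\'e--Hopf formula for the pressure and on the sharp isoperimetric inequality.
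\end{abstract}

\tableofcontents

\section{Introduction}

Which patterns of streamlines occur in steady flows of an ideal fluid filling a given vessel? Arnold \cite{Arn74} and Moffatt \cite{Mof} proposed to realize an arbitrary pattern by minimizing the energy of a divergence-free field under volume-preserving deformations. In the plane this is Arnold's Dirichlet problem: given a function $H_0$ on a domain $M$, minimize
\[
E(H)=\frac12\int_M|\nabla H|^2\,dx\qquad\text{on the orbit}\qquad \orb=\{H_0\circ\phi\mid \phi\in\SDiff(M)\}.
\]
If $M$ is a disk and $H_0$ has one critical point, the minimizer is the radial rearrangement of $H_0$ \cite{Arn74}. In general there is no smooth minimizer \cite{GK}. Izosimov and Khesin \cite{IK} classified the orbits by measured Reeb graphs, and determined which vorticities belong to a smooth steady flow for \emph{some} metric on $M$.

In this paper we keep the Euclidean metric and prescribe the stream function, as in Arnold's original question. We show that the problem always has a Lipschitz solution in the closure of the orbit.

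\begin{example}
Let $H_0$ be a function on a disk with two maxima and a saddle. The space of connected components of its levels is a Y-shaped graph $\Gamma$, and the area gives a measure on $\Gamma$. As the energy decreases, the two lobes of the separatrix tend to become round and press against each other. Numerical experiments suggest that in the limit they touch along an arc, across which the function has a singularity of type $|x|$, see \cite{ArnPr} and \cite[Chapter III]{AK}. Such a limit lies outside the orbit but has the same measured graph. Its velocity field is bounded and has a vortex sheet.
\end{example}

Our main result establishes the regularity predicted by this picture, for all domains and all topologies. It involves no convexity, symmetry or smallness assumption.

\medskip
\noindent{\bf Theorem A (= Theorem \ref{thm:main}).}
{\it Let $M\subset\R^2$ be a compact domain with smooth boundary, and let $H_0$ be a simple Morse function on $M$. Then $E$ attains its minimum over the uniform closure of the orbit of $H_0$ at a Lipschitz function $H$. The field $u=\nabla^\perp H$ is a steady weak solution of the Euler equation. Its pressure is bounded, and continuous inside $M$.}

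\medskip
\noindent{\bf Theorem B (= Corollary \ref{cor:graphs}).}
{\it Every measured Reeb graph compatible with $M$ is the measured Reeb graph of the stream function of a bounded steady flow in $M$.}
\medskip

One might expect singularities to come only from saddles. The shape of the domain can also force them.

\medskip
\noindent{\bf Theorem C (= Theorem \ref{thm:example}).}
{\it There are a simply connected domain and a function $H_0$ with one critical point for which the minimizer constructed in Theorem A is not of class $C^1$, and $E$ has no minimum on the orbit itself.}
\medskip

The closest earlier work is that of Laurence and Stredulinsky \cite{LS}, who obtained minimizers of finite energy in weakly closed classes of planar magnetic fields with prescribed topology. The existence of a minimizer in $W^{1,2}$ is the soft part of Theorem A as well. What is new is the bound on the velocity up to the separatrices and the boundary, and the regularity of the pressure. Smooth steady flows with prescribed orbit of the vorticity were constructed by Choffrut and \v Sver\'ak \cite{ChSv} near nondegenerate flows without stagnation points. Perturbations of smooth flows with several critical points were recently studied by Elgindi and Huang \cite{EH}.

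Here is the plan of the proof. We keep the topological constraint exact and replace the constraint on areas by a penalty of strength $\Lambda$. As in \cite{AAC}, the aim is to show that the constraint holds exactly once $\Lambda$ is large. The pressure $p$ and the direction $\theta$ of a steady flow satisfy the Cauchy--Riemann type system $\nabla p=-|u|^2\nabla^\perp\theta$, which underlies the rigidity theorems of Hamel and Nadirashvili \cite{HN} and of Gui, Xie and Xu \cite{GXX}. We deduce from it that the flux of $\nabla p/|u|^2$ through an isobar is given by a count of vertices of $\Gamma$. This bounds the flow in terms of the pressure at the saddles.

The main difficulty is to bound the latter, that is, to exclude thin fast jets along a long and folded separatrix. A simple saddle accounts for the flux $2\pi$. For this value the isoperimetric inequality says precisely that the region $\{p>s\}$ near the saddle has nonnegative action $\int(\frac12|u|^2-p+s)$. Comparing the action of the streamlines with their length in the Maupertuis--Jacobi metric, we then get a De Giorgi type inequality for the width of the jets.

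\section{The Dirichlet problem and measured Reeb graphs}

\subsection{Monotone maps and the closure of an orbit}

Throughout the paper $M\subset\R^2$ is a compact connected domain with smooth boundary. We denote by $\SDiff(M)$ the group of diffeomorphisms that preserve the area form and each component of $\partial M$. (If components may be permuted, an orbit becomes a finite union of our orbits, and the results are the same.) We write $dx$ for area, $dl$ for length, and $\kappa$ for the signed curvature of $\partial M$.

As in \cite{IK}, a Morse function $H_0$ is \emph{simple} if it is locally constant on $\partial M$, has no critical points there, and has at most one critical point on each connected component of a level set. These components form a finite tree $\Gamma$, and $H_0=f\circ\Pi_0$, where $\Pi_0\colon M\to\Gamma$ is the projection. The triple $(\Gamma,f,\mu)$ with $\mu=(\Pi_0)_*dx$ is the \emph{measured Reeb graph}. Its leaves correspond to extrema and to boundary components. The other vertices are trivalent, and we call them saddles.

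We give $\Gamma$ the length element $dt=|df|$ and write $d\mu=T\,dt$. The period $T$ is smooth and positive away from the saddles, up to the leaves. If $t$ is the distance to a saddle along an edge, then $T=T_1(t)\log(1/t)+T_2(t)$ with smooth $T_1,T_2$ and $T_1(0)>0$, see \cite[Section 3.1]{IK}. Hence we can fix $d<1/2$, smaller than a third of each edge, such that at every saddle
\begin{equation}\label{eq:T}
T'\le0,\qquad T\le K\log(1/t)\qquad\text{for }0<t\le d .
\end{equation}
Here and below, \emph{$K$ denotes positive constants depending only on $M$ and $H_0$.}

\begin{definition}
A continuous map $\Pi\colon M\to\Gamma$ is \emph{monotone} if its fibers are connected or empty. It is \emph{admissible} if, in addition, $\Pi=\Pi_0$ on $\partial M$ and $H=f\circ\Pi\in W^{1,2}(M)$. In this case we put $u=\nabla^\perp H$, $E(\Pi)=E(H)$ and $\nu=\Pi_*dx$.
\end{definition}

Preimages of connected sets under a monotone map are connected. A uniform limit $\Pi$ of monotone maps $\Pi_k$ is monotone. Indeed, any neighborhood of a fiber $\Pi^{-1}(y)$ contains a connected set $\Pi_k^{-1}(J)\supset\Pi^{-1}(y)$, where $J$ is a small ball around $y$. When convenient, we extend an admissible map to the sphere by constants on the components of the complement of $M$.

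Given an edge with coordinate $t$, we denote by $h\colon M\to\R$ the composition of $\Pi$, the retraction of $\Gamma$ onto this edge, and $t$. Thus $\nabla h=\pm\nabla H$ over the open edge, and $\nabla h=0$ almost everywhere else. For interior points $t$ we put $\gamma_t=\{h=t\}$. The preimage of one of the two components of $\Gamma\setminus\{t\}$ lies in the convex hull of $\gamma_t$. Therefore
\begin{equation}\label{eq:diam}
\text{if both components have $\nu$-measure at least $1/K$, then }\operatorname{diam}\gamma_t\ge 1/K .
\end{equation}

\begin{proposition}\label{prop:closure}
A function $H\in W^{1,2}(M)$ lies in the uniform closure $\overline\orb$ of the orbit of $H_0$ if and only if $H=f\circ\Pi$ for an admissible map with $\nu=\mu$.
\end{proposition}

\begin{proof}
Let $H_0\circ\phi_k\to H$ uniformly. A connected subset of $\Gamma$ on which $f$ has small oscillation has small diameter. Hence the maps $\Pi_0\circ\phi_k$ are equicontinuous, and any limit is the required map.

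Conversely, let $\Pi$ be admissible with $\nu=\mu$. Take finitely many short disjoint intervals $I_j$ inside the edges that cut $\Gamma$ into small pieces. Approximating $h$ by a smooth function, we find in $\Pi^{-1}(I_j)$ a smooth Jordan curve $c_j$ separating the preimages of the two components of $\Gamma\setminus I_j$. It divides the area of $M$ in the same way as $\Pi_0^{-1}(t_j)$ for some $t_j\in I_j$. The two systems of curves cut $M$ into planar pieces with the same adjacency, the same components of $\partial M$ and the same areas. By Moser's theorem some $\phi\in\SDiff(M)$ takes the pieces of the first system to those of the second. Then $\Pi_0\circ\phi$ is uniformly close to $\Pi$.
\end{proof}

\begin{lemma}\label{lem:compact}
Any sequence of admissible maps $\Pi_k$ of bounded energy has a subsequence converging almost everywhere to an admissible map $\Pi$. The convergence becomes uniform after retraction onto any subtree obtained from $\Pi(M)$ by slightly shortening the edges that end at its non-boundary leaves.
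\end{lemma}

\begin{proof}
The functions $h_k$ associated with the edges are bounded in $W^{1,2}$, so a subsequence of $\Pi_k$ converges almost everywhere to some map $\Pi$. Let $\Gamma_1$ be the smallest closed subtree containing the boundary vertices and the support of $\Pi_*dx$. Let $\Gamma_2$ be obtained from $\Gamma_1$ by shortening, and let $r$ be the retraction onto $\Gamma_2$. The maps $r\circ\Pi_k$ are monotone. For large $k$, the preimage of each leaf of $\Gamma_2$ contains a boundary component or has area bounded from below.

By the Courant--Lebesgue lemma, every point of $M$ is the center of a disk $D$, with radius between two small numbers independent of $k$, such that $r\circ\Pi_k$ sends $M\cap\partial D$ to a connected set $J$ of small diameter. Each component of $\Gamma_2\setminus J$ contains a leaf. So its preimage is connected, misses $\partial D$, and is too large to fit in $D$. Hence $M\cap D$ is sent into $J$, and the maps $r\circ\Pi_k$ are equicontinuous. Letting $\Gamma_2$ increase to $\Gamma_1$, we see that $\Pi$ is a uniform limit of monotone maps and that $\Pi(M)=\Gamma_1$.
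\end{proof}

\subsection{Lipschitz minimizers}

We call $u=\nabla^\perp H$ a \emph{steady flow with pressure $p$} if
\begin{equation}\label{eq:euler}
\int_M(u\otimes u+p\,\mathrm{Id}):\nabla X\,dx=0
\end{equation}
for all smooth vector fields $X$ tangent to $\partial M$. If $H=f\circ\Pi$ is Lipschitz, the circulation $\cc(t)=\int_{\gamma_t}|u|\,dl$ is defined for almost all $t$. Put
\[
N=2\pi\cdot\#\{\text{saddles of }\Gamma\}+\int_{\partial M}|\kappa|\,dl .
\]

\begin{theorem}\label{thm:main}
For every simple Morse function $H_0$ on $M$ there is a minimizer $H=f\circ\Pi$ of $E$ on $\overline\orb$ with the following properties.
\begin{enumerate}
\item $H$ is Lipschitz on $M$.
\item $u=\nabla^\perp H$ is a steady flow. Its pressure $p$ belongs to $L^\infty\cap W^{1,2}(M)$ and is continuous in the interior of $M$.
\item Bernoulli's law holds: $p+\frac12|u|^2=B\circ\Pi$ for a bounded function $B$ on $\Gamma$. On each edge, $(\cc-BT)'=-BT'$ in the sense of distributions.
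\item For all $s<s'$ one has $\int_{\{s<p<s'\}}|\nabla p|\,dx\le\big(2N E(H)(s'-s)\big)^{1/2}$.
\end{enumerate}
\end{theorem}

The equation in iii) is a weak form of the relation $\cc'=TB'$, the averaged equilibrium equation of Grad, Hu and Stevens \cite{GHS}.

\begin{corollary}\label{cor:graphs}
Let $(\Gamma,f,\mu)$ be a measured Reeb graph compatible with $M$ in the sense of \cite{IK}, that is, a tree of total measure $|M|$ with one boundary vertex for each component of $\partial M$. Then there is a bounded steady flow in $M$ whose stream function has the measured Reeb graph $(\Gamma,f,\mu)$.
\end{corollary}

\begin{proof}
By \cite[Theorem A]{IK}, such a graph comes from a simple Morse function $H_0$ on $M$. The connected components of the levels of the minimizer $H=f\circ\Pi$ are the fibers of $\Pi$, and $\Pi_*dx=\mu$.
\end{proof}

\begin{remark}
We do not claim that the minimizer is unique, or that every minimizer is Lipschitz. Nor do we discuss whether the minimum over $\overline\orb$ equals the infimum over $\orb$.
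\end{remark}

Sections \ref{sect:pressure} and \ref{sect:saddle} contain the proof of Theorem \ref{thm:main}. One technical construction is postponed to Appendix A.

\section{The pressure of approximate minimizers}\label{sect:pressure}

\subsection{The penalized problem}

Let $\Lambda$ be a number that is large in comparison with all the constants $K$ below. Let $\mathcal B$ be the set of continuous functions $B\in W^{1,2}(\Gamma)$ such that
\[
0\le B\le6\Lambda\ \text{ on }\Gamma,\qquad B\le\Lambda\ \text{ at the saddles.}
\]
For $\eps\ge0$ put
\begin{equation}\label{eq:P}
P_\eps(\nu)=\sup_{B\in\mathcal B}\Big(\int_\Gamma B\,d(\nu-\mu)-\frac\eps2\int_\Gamma B'^2dt\Big),\qquad J_\eps(\Pi)=E(\Pi)+P_\eps(\Pi_*dx).
\end{equation}
Then $P_\eps\ge0$ and $P_\eps(\mu)=0$. In terms of the total variation norm,
\begin{equation}\label{eq:TV}
P_0(\nu)\ge\tfrac12\Lambda\|\nu-\mu\|,\qquad P_0(\tilde\nu)\le P_0(\nu)+6\Lambda\|\tilde\nu-\nu\| .
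\end{equation}
Since $P_\eps$ is weakly lower semicontinuous, Lemma \ref{lem:compact} gives an admissible minimizer $\Pi_\eps$ of $J_\eps$, and $J_\eps(\Pi_\eps)\le E(H_0)$. For $\eps>0$ the supremum defining $P_\eps(\nu_\eps)$ is attained at a function $B_\eps$, unique up to an additive constant. We normalize it by $\min B_\eps=0$. It satisfies
\begin{equation}\label{eq:VI}
\int\varphi\,d(\nu_\eps-\mu)\le\eps\int B_\eps'\varphi'\,dt\qquad\text{if }B_\eps+\tau\varphi\in\mathcal B\text{ for small }\tau>0 .
\end{equation}

\begin{lemma}\label{lem:limit}
Along a sequence $\eps\to0$, the maps $\Pi_\eps$ converge as in Lemma \ref{lem:compact} to a minimizer $\Pi$ of $J_0$. Moreover, $u_\eps\to u$ in $L^2$, $\eps\int B_\eps'^2dt\to0$, and $\|\nu-\mu\|\le K/\Lambda$.
\end{lemma}

\begin{proof}
For any $B\in\mathcal B$, inequality \eqref{eq:VI} with $\varphi=B-B_\eps$ gives
\[
\inf J_0\ge J_\eps(\Pi_\eps)\ge E(\Pi_\eps)+\int B\,d(\nu_\eps-\mu)-\frac\eps2\int B'^2dt+\frac\eps2\int(B_\eps'-B')^2dt .
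\]
Let $\eps\to0$ and take the supremum over $B$. We get
\[
\limsup\Big(E(\Pi_\eps)+\frac\eps2\int B_\eps'^2dt\Big)+P_0(\nu)\le\inf J_0\le E(\Pi)+P_0(\nu).
\]
All claims follow from the lower semicontinuity of $E$ and from \eqref{eq:TV}.
\end{proof}

From now on $\eps$ is a small member of this sequence, and we pass to subsequences freely. As $\Lambda$ is large, $\Pi(M)$ misses at most short ends of the edges leading to extrema. So the convergence is uniform after retraction onto the $d$-neighborhood of a saddle. Also, \eqref{eq:diam} applies to $\Pi$ and $\Pi_\eps$ at all interior points of edges within distance $d$ of a saddle, and at all points whose distance to some vertex lies in $[d/2,d]$.

\emph{Until the end of the proof of Proposition \ref{prop:bounds} we fix $\eps>0$ and omit the index $\eps$.}

The function $B$ is Lipschitz. Indeed, on each maximal interval of an edge where $0<B<6\Lambda$ we have $\eps B''=\mu-\nu$, so the oscillation of $B'$ is at most $2|M|/\eps$. On all but finitely many of these intervals $B'$ has mean zero, and outside them $B'=0$ almost everywhere. Put
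\[
b=B\circ\Pi,\qquad p=b-\tfrac12|u|^2 .
\]
Then $|\nabla b|\le\operatorname{Lip}(B)|u|$ and $u\cdot\nabla b=0$.

The field $u$ may reverse its direction across a curve. As is usual for inner variations (see e.g.\ \cite{IKO}), we therefore work with the Hopf differential. Identify $\R^2$ with $\mathbb C$, and put $q=u^2$ and $\Sigma=\{q=0\}$. Outside $\Sigma$ write $q=|u|^2e^{2i\theta}$, where $\theta$ is defined modulo $\pi$.

\begin{lemma}\label{lem:EL}
\begin{enumerate}
\item The pair $(u,p)$ satisfies \eqref{eq:euler}, and $q,p,b\in W^{1,r}(M)$ for all $r<\infty$.
\item Along $\partial M\setminus\Sigma$ one has $d\theta=\kappa\,dl$. In $M\setminus\Sigma$,
\begin{equation}\label{eq:CR}
\nabla p=-|u|^2\nabla^\perp\theta,\qquad dp\wedge d\theta=|u|^{-2}|\nabla p|^2dx .
\end{equation}
\item Near a point of $M\setminus\Sigma$ lying over an open edge, $h=\varphi(\tilde H)$, where $\tilde H\in C^1$, $\nabla^\perp\tilde H=|u|e^{i\theta}$, and $\varphi$ is a Lipschitz function with $|\varphi'|=1$ almost everywhere.
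\item On each edge, the function $A=\cc+\frac\eps2B'^2-BT$ satisfies $A'=-BT'$.
\end{enumerate}
\end{lemma}

\begin{proof}
We use two families of variations. In both, the expression maximized in \eqref{eq:P} is differentiable in the parameter, and by strong concavity its maximizer varies continuously in $W^{1,2}/\R$. Hence $P_\eps$ can be differentiated with $B$ frozen.

First transport $\Pi$ by the flow of a field $X$ tangent to $\partial M$. The derivative of $E$ is $\int(u\otimes u-\frac12|u|^2\mathrm{Id}):\nabla X$, and that of $P_\eps$ is $\int b\Div X$. This gives \eqref{eq:euler}, which can be written as
\[
\operatorname{Re}\int_M\bar q\,\partial_{\bar z}X\,dx=\int_M\nabla b\cdot X\,dx .
\]
Thus $\partial_zq=-2\partial_{\bar z}b$ inside $M$. The left-hand integral is conformally invariant if $\bar q\,dz^2$ is treated as a quadratic differential. After a conformal straightening of the boundary, $q$ therefore extends by reflection to a solution of an equation of the same kind, with right-hand side controlled by $|\nabla b|$. The Calder\'on--Zygmund estimate gives $q\in W^{1,2}(M)$, hence $\nabla b\in L^r$, hence $q\in W^{1,r}(M)$. The reflection also shows that $\bar q\,dz^2$ is real along $\partial M$, so $d\theta=\kappa\,dl$ there.

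Let $\partial_1,\partial_2$ be the derivatives in the directions $e^{i\theta}$ and $ie^{i\theta}$. Since $\partial_1b=0$, the equation for $q$ becomes $\partial_1p=|u|^2\partial_2\theta$, $\partial_2p=-|u|^2\partial_1\theta$. This is \eqref{eq:CR}. Further, $\Div(|u|e^{i\theta})=-\partial_1p/|u|+|u|\partial_2\theta=0$, so $\tilde H$ exists locally. As $\nabla h=\pm\nabla\tilde H$ almost everywhere, iii) follows.

Next compose $\Pi$ with the map $y(t)=t+\tau\varphi(t)$, where $\varphi$ is smooth and supported inside an edge. In terms of $B\circ y\in\mathcal B$, again denoted by $B$, the expression in \eqref{eq:P} becomes
\[
\int B\,d\nu-\int B\,T(y)y'\,dt-\frac\eps2\int \frac{B'^2}{y'}\,dt .
\]
The energy over the edge becomes $\frac12\int y'^2\cc\,dt$. Differentiation at $\tau=0$ gives $\int(A\varphi'-BT'\varphi)\,dt=0$.
\end{proof}

\subsection{A Poincar\'e--Hopf formula for the pressure}

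Call a level $\gamma_t$ \emph{regular} if it is a $C^1$ Jordan curve that misses $\Sigma$ and is tangent to $e^{i\theta}$. For such a curve, oriented counterclockwise, $\int_{\gamma_t}d\theta=2\pi$.

\begin{lemma}\label{lem:sard}
Almost every nonempty level is regular. In particular, the compact set $p(\Sigma)=B(\Pi(\Sigma))$ has measure zero.
\end{lemma}

\begin{proof}
For $\zeta>0$, the area form of the $q$-plane divided by $|q|+\zeta$ has a primitive of norm at most $1$. Hence, for a cutoff function $\chi\ge0$ supported inside $M$,
\[
\Big|\int\chi\,\frac{|\partial_zq|^2-|\partial_{\bar z}q|^2}{|q|+\zeta}\,dx\Big|\le\int|\nabla\chi||\nabla q|\,dx .
\]
Since $|\partial_zq|^2\le\operatorname{Lip}(B)^2|q|$, letting $\zeta\to0$ shows that $|u|=|q|^{1/2}\in W^{1,2}_{\rm loc}$.

By the coarea formula, for almost every $t$ the continuum $\gamma_t$ has finite length, meets $\Sigma$ in a set of zero length, and satisfies $\int_{\gamma_t}|u|^{-1}|\nabla|u||\,dl<\infty$. For almost every $t$ this integral also bounds the oscillation of $\log(|u|+\zeta)$ on $\gamma_t$ for all rational $\zeta>0$. To see this, mollify $\log(|u|+\zeta)$ and use that a continuum of finite length is connected by rectifiable arcs. Hence $\gamma_t$ misses $\Sigma$. By Lemma \ref{lem:EL}\,iii) it is locally a finite union of level curves of $\tilde H$. Being connected, it is a Jordan curve.
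\end{proof}

Define the \emph{flux} through an isobar by $\Phi(s)=\int_{\{p=s\}}|u|^{-2}|\nabla p|\,dl$.

\begin{proposition}\label{prop:flux}
Let $n_3(s)$ and $n_1(s)$ be the numbers of trivalent vertices and of non-boundary leaves of the tree $\Pi(M)$ at which $B>s$. Then for almost every $s$
\begin{equation}\label{eq:flux}
\Phi(s)=2\pi\big(n_3(s)-n_1(s)\big)+\int_{\partial M\cap\{p>s\}}\kappa\,dl .
\end{equation}
If a region in the interior of $M$ is bounded by regular levels on which $B<s$, the same formula, without the last term, holds for the flux and the vertices in this region.
\end{proposition}

\begin{proof}
Take a closed interval $I$ that misses $p(\Sigma)$ and the values of $B$ at the vertices of $\Pi(M)$. Let $G$ be a smooth nondecreasing function, equal to $0$ below $I$ and to $1$ above $I$. By \eqref{eq:CR} and the coarea formula, $\int G'\Phi\,ds=\int dG(p)\wedge d\theta$. The function $G(p)-G(b)$ vanishes near $\Sigma$, so
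\[
\int_Md\big(G(p)-G(b)\big)\wedge d\theta=\int_{\partial M}\big(G(p)-G(b)\big)\kappa\,dl .
\]
The form $dG(b)$ is supported in finitely many annuli that miss $\Sigma$ and are bounded by regular levels. By the Stokes formula, each edge contributes to $\int dG(b)\wedge d\theta$ the difference of the values of $2\pi G(B)$ at its outer and inner ends. A trivalent vertex is the outer end of two edges and the inner end of one. A non-boundary leaf is an inner end. The terms at the boundary vertices add up to $\int_{\partial M}G(b)\kappa\,dl$. This proves \eqref{eq:flux}. The local version is proved in the same way, since $G(p)=G(b)=0$ on the bounding levels.
\end{proof}

We combine this formula with the Cauchy--Schwarz inequality on isobars, in the manner of Talenti \cite{Tal}:
\begin{equation}\label{eq:CS}
\operatorname{length}(\{p=s\})^2\le\Phi(s)\int_{\{p=s\}}\frac{|u|^2}{|\nabla p|}\,dl .
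\end{equation}

\begin{corollary}\label{cor:flux}
\begin{enumerate}
\item $\Phi\le N$ almost everywhere. For $s>\Lambda$ one has $\Phi(s)\le K\operatorname{length}(\partial M\cap\{p>s\})$, and for $s<0$ one has $\Phi(s)\le K\operatorname{length}(\partial M\cap\{p\le s\})$.
\item For interior points $t_1<t_2$ of an edge of $\Pi(M)$, one has $p\le\max(B(t_1),B(t_2))$ on $\{t_1\le h\le t_2\}$.
\item If a region $R$ is bounded by regular levels on the three edges at a saddle, and $B<s$ on these levels, then
\[
\int_{R\cap\{p>s\}}\big(\tfrac12|u|^2-p+s\big)\,dx\ge0 .
\]
\item Let $D$ be a connected open set with closure in the interior of $M$. For almost every $s$ between $\max_{\partial D}p$ and $\sup_Dp$, or between $\inf_Dp$ and $\min_{\partial D}p$, the flux through $D\cap\{p=s\}$ is at least $\pi$.
\end{enumerate}
\end{corollary}

\begin{proof}
For i), note that $n_3(s)=0$ for $s>\Lambda$. For $s<0$ the numbers $n_3(s)$, $n_1(s)$ are constant, while $\Phi(s)=0$ for $s<\min p$.

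In ii) we may assume by continuity that the two levels are regular. The flux between them vanishes for almost all $s>\max(B(t_1),B(t_2))$, so $(p-s)_+$ is constant there, and hence zero.

In iii) the flux through $R\cap\{p=\sigma\}$ is at most $2\pi$ for $\sigma>s$. The isoperimetric inequality and \eqref{eq:CS} give
\[
4\pi\,|R\cap\{p>\sigma\}|\le2\pi\int_{R\cap\{p=\sigma\}}\frac{|u|^2}{|\nabla p|}\,dl ,
\]
and we integrate over $\sigma>s$.

In iv), take $G$ as in the last proof, with $I$ in the given range. The integral $\int_DdG(p)\wedge d\theta$ is positive. By the Stokes formula it equals an integral of $d\theta$ over closed curves, so it is a multiple of $\pi$.
\end{proof}

\subsection{Uniform bounds and passage to the limit}

\begin{proposition}\label{prop:bounds}
One has $\|p\|_{L^1}+\|b\|_{L^1}\le K$, $|p|\le2\Lambda$ and $B\le5\Lambda$. On each edge, at distance $t^*\in[d/2,d]$ from either end, there is a regular level with $B(t^*)+|A(t^*)|\le K$.
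\end{proposition}

\begin{proof}
Let $p_0$ be a median of $p$. For $s>p_0$, the relative isoperimetric inequality in $M$, \eqref{eq:CS} and the bound $\Phi\le N$ give $|\{p>s\}|\le K\int_{\{p=s\}}|u|^2|\nabla p|^{-1}dl$. The same holds for $|\{p<s\}|$ if $s<p_0$. Integration in $s$ yields $\|p-p_0\|_{L^1}\le K$, and so $\|b-p_0\|_{L^1}\le K$.

By \eqref{eq:diam} and the coarea formula,
\[
\int_{d/2}^d|B-p_0|^{1/2}dt\le K\int_M|b-p_0|^{1/2}|u|\,dx\le K .
\]
Also $\int_\Gamma(\cc+\eps B'^2)\,dt\le K$. So there is a regular level $t^*\in[d/2,d]$ at which $|B-p_0|\le K$ and $|A+p_0T|\le K$. Consider the function
\[
S=-A/T=B-(\cc+\tfrac\eps2B'^2)/T,\qquad\text{for which}\qquad S'=(\cc+\tfrac\eps2B'^2)\,T'/T^2 .
\]
By \eqref{eq:T}, $S$ increases towards each saddle within distance $d$ of it. Elsewhere its variation is at most $K$. Hence $B\ge S\ge p_0-K$ on all edges. Since $\min B=0$, we get $p_0\le K$. Since $b\ge0$, we get $p_0\ge-K$. This proves the first and the last claims, together with the inequality
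\begin{equation}\label{eq:cbound}
\cc\le(B+K)\,T .
\end{equation}

Let $m(s)=|\{p>s\}|$, so that $m(\Lambda)\le K/\Lambda$. For $s>\Lambda$, the trace inequality for sets of small area gives $\operatorname{length}(\partial M\cap\{p>s\})\le K\operatorname{length}(\{p=s\})$. By Corollary \ref{cor:flux}\,i) and \eqref{eq:CS},
\[
m(s)^{1/2}\le K\operatorname{length}(\{p=s\})\le K\int_{\{p=s\}}\frac{|u|^2}{|\nabla p|}\,dl\le-K\Lambda\,m'(s),
\]
because $|u|^2=2(b-s)\le12\Lambda$ on the isobar. Thus $m$ vanishes at $\Lambda+K\Lambda^{1/2}\le2\Lambda$. The same argument for the sets $\{p<s\}$ with $-2\Lambda\le s\le-\Lambda$ shows that $p\ge-2\Lambda$.

Finally, over the set $\{B>5\Lambda\}$ we have $|u|^2\ge2(B-2\Lambda)\ge B+K$. There $(B+K)\,d\nu\le\cc\,dt$, and \eqref{eq:cbound} gives $\nu\le\mu$. Now \eqref{eq:VI} with $\varphi=-(B-5\Lambda)_+$ shows that $(B-5\Lambda)_+$ is constant, and hence zero.
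\end{proof}

We restore the index $\eps$. We have shown that $|u_\eps|^2\le14\Lambda$. Hence $\int|\nabla p_\eps|^2dx\le14\Lambda\int\Phi_\eps\,ds\le K\Lambda^2$, and we may assume that $p_\eps\to p$ weakly in $W^{1,2}$. We may also assume that $u_\eps\to u$, $p_\eps\to p$ and $b_\eps\to b=p+\frac12|u|^2$ almost everywhere. Equation \eqref{eq:euler} and the bounds on $u,p,b$ pass to the limit. So does the estimate in Theorem \ref{thm:main}\,iv), which for $p_\eps$ follows from $\Phi_\eps\le N$ and the Cauchy--Schwarz inequality. Since the constraint $B_\eps\le6\Lambda$ is inactive, \eqref{eq:VI} gives
\begin{equation}\label{eq:semi}
\eps B_\eps''\le\mu-\nu_\eps\quad\text{on open edges, with equality where }B_\eps>0 .
\end{equation}
We shall also use the following standard consequence of weak convergence in $W^{1,2}$. Given an interior point, a subsequence of $p_\eps$ converges to $p$ uniformly on almost every small circle around it.

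\begin{proposition}\label{prop:limit}
\begin{enumerate}
\item The function $p$ is continuous in the interior of $M$.
\item One has $b=B\circ\Pi$ for a bounded measurable function $B$ on $\Gamma$.
\item Outside the saddles, $\nu\le\mu$. On the fiber over a saddle, $p\ge\Lambda$ almost everywhere.
\item The functions $A_\eps$ converge to a function $A$, locally uniformly on open edges. On any open interval where $\nu=\mu$, one has $A=\cc-BT$ and $A'=-BT'$.
\end{enumerate}
\end{proposition}

\begin{proof}
i) Fix an interior point. As $p\in L^\infty\cap W^{1,2}$, there are circles shrinking to this point on which $p$ tends uniformly to a constant $c$, and on each of which $p_\eps\to p$ uniformly. Suppose that $c$ is not the essential limit of $p$ at the point. Then for some $\zeta>0$, infinitely many of the annuli between consecutive circles have $|p-c|<\zeta$ on the boundary and, say, $p>c+3\zeta$ on a subset of positive area. For small $\eps$, Corollary \ref{cor:flux}\,iv) applies to more than $N/\pi$ of them and to almost all $s\in(c+\zeta,c+2\zeta)$. This contradicts $\Phi_\eps\le N$.

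ii) Let $\psi$ be smooth with mean zero, and write $\psi=\Div X$ with $X$ tangent to $\partial M$. By \eqref{eq:euler}, the derivative of $E$ along the flow of $X$ is $-\int b\psi\,dx$. Since $\Pi$ minimizes $J_0$, \eqref{eq:TV} gives $|\int b\psi\,dx|\le6\Lambda\|\Pi_*(\psi\,dx)\|$. By approximation in $L^1$ this holds for all bounded $\psi$ with mean zero. Take $\psi=b-B\circ\Pi$, where $B\circ\Pi$ is the conditional expectation of $b$ given $\Pi$. We obtain $\int\psi^2dx=0$.

iii) By Lemma \ref{lem:limit}, the right-hand side of \eqref{eq:VI} tends to zero for each fixed $\varphi$. Taking $\varphi\ge0$ that vanishes at the saddles gives the first claim. For the second, take $\varphi=\chi(\Lambda-B_\eps)_+$, where $0\le\chi\le1$ equals $1$ at the saddle. In the limit, $\int(\chi\circ\Pi)(\Lambda-b)_+dx\le\Lambda\mu(\supp\chi)$. Now shrink the support of $\chi$, and note that $u=0$ almost everywhere on a fiber.

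iv) The convergence follows from Lemma \ref{lem:EL}\,iv) and Proposition \ref{prop:bounds}. For smooth $\varphi$ supported inside an edge, we may use $\pm\varphi B_\eps$ in \eqref{eq:VI}. This gives $\int\varphi B_\eps\,d(\nu_\eps-\mu)\to0$, so $B_\eps T\,dt\to B\,d\nu$ weakly. Also $\cc_\eps\,dt\to\cc\,dt$ weakly and $\eps B_\eps'^2\to0$ in $L^1$. It remains to pass to the limit in Lemma \ref{lem:EL}\,iv).
\end{proof}

Thus $\Pi$ satisfies the constraint $\nu=\mu$ unless the fiber over some saddle has positive area, and on such a fiber the pressure is at least $\Lambda$. In the next section we show that the pressure cannot become so high.

\section{The flow near a separatrix}\label{sect:saddle}

\subsection{The width of a jet}

Fix a saddle $v$. On each of its three edges let $t$ be the distance to $v$. We let $s$ range over the countable set consisting of $\Lambda/8$, $\Lambda/2$ and the numbers
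\[
s_k=\Lambda/2-2^{-k}\Lambda/4,\qquad k\ge0 .
\]
For each such $s$ and each of the three edges put $t_\eps=\min\{t\ge0\mid B_\eps(t)\le s\}$. Then $t_\eps\le t^*$, and we may assume that $t_\eps\to t_0=t_0(s)$.

By \eqref{eq:semi} we have $\nu=\mu$ on $(0,t_0)$, and clearly $B\ge s$ there. As $\|b\|_{L^1}\le K$, it follows that $t_0\le K/\Lambda<d/8$. Corollary \ref{cor:flux}\,ii) shows that $p_\eps\le s$ on $\{t_\eps<h_\eps\le t^*\}$. Hence
\begin{equation}\label{eq:outside}
p\le s\quad\text{on }\{t_0<h<d/2\}.
\end{equation}
Let $W(s)$ be the union of the three sets $\{0<h<t_0(s)\}$, and let $\delta(s)$ be the sum of the three numbers $t_0(s)$. One can think of $W(s)$ as a fast jet along the separatrix, and of $\delta(s)$ as its width measured by the stream function.

\begin{proposition}\label{prop:key}
For $\Lambda/4\le s<s'$ one has $\delta(s')\le K\big(\Lambda/(s'-s)\big)^2\,\delta(s)^{5/4}$.
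\end{proposition}

\begin{proof}[Proof of Theorem \ref{thm:main}]
By the proposition, $\delta(s_{k+1})\le K4^k\delta(s_k)^{5/4}$, while $\delta(s_0)\le K/\Lambda$. For large $\Lambda$ this implies $\delta(s_k)\to0$, so $\delta(\Lambda/2)=0$. Let $R$ be the preimage of the open $d/4$-neighborhood of $v$. By \eqref{eq:outside}, $p\le\Lambda/2$ on $R\setminus\Pi^{-1}(v)$. On $\Pi^{-1}(v)$ we have $p\ge\Lambda$ almost everywhere. Since $p$ is continuous and $R$ is connected, the fiber $\Pi^{-1}(v)$ has zero area.

This holds for every saddle. Hence $\nu\le\mu$ on $\Gamma$, and so $\nu=\mu$. On admissible maps with $\nu=\mu$ the functional $J_0$ equals $E$. By Proposition \ref{prop:closure}, $H=f\circ\Pi$ therefore minimizes $E$ on $\overline\orb$. Properties i)--iv) were established in Proposition \ref{prop:limit} and the paragraph before it.
\end{proof}

To prove Proposition \ref{prop:key} we measure streamlines in the Maupertuis--Jacobi metric $g_s\,dl$, where
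\[
g_s=\sqrt{2(s-p)_+}\,.
\]
We first show that this length almost does not decrease as a streamline moves towards the separatrix. Then we estimate it from below at the edge of the jet.

\subsection{The Jacobi length of streamlines}

The length could drop abruptly at a level containing a valley of $h$, that is, a vortex sheet along which $h$ has a local minimum. The first lemma excludes this. \emph{In the next three lemmas and their proofs, $h,p,u,B,\gamma_t$ refer to $\Pi_\eps$.}

\begin{lemma}\label{lem:valley}
Let $0<t_1<d$, and suppose that $p\le B(t_1)$ on $\{t_1\le h\le t_1+\eta\}$ for some $\eta>0$. Then $h$ has no local minimum at points of $\gamma_{t_1}\setminus\Sigma$.
\end{lemma}

\begin{proof}
Suppose that $x$ is such a point. Take a short segment through $x$, orthogonal to $e^{i\theta(x)}$, on which $h\ge t_1$, the angle $\theta$ is almost constant, and $p<B(t_1)-c$ with $c>0$. By Lemma \ref{lem:EL}\,iii), the segment contains points with $h>t_1$ on both sides of $x$.

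We claim that there are a regular level $t_2>t_1$, arbitrarily close to $t_1$, and a number $\sigma>B(t_1)-c$ such that
\begin{equation}\label{eq:sep}
p<\sigma\ \text{ on }\gamma_{t_2},\qquad p>\sigma\ \text{ on }\Sigma\cap\{t_1\le h\le t_2\}.
\end{equation}
Suppose first that $B$ takes values below $B(t_1)$ arbitrarily close to $t_1$ on the right. Choose an interval $[\sigma',\sigma]$ just below $B(t_1)$ that misses $p(\Sigma)$. Then take $t_2$ just before the first point to the right of $t_1$ where $B=\sigma'$. In the opposite case, $B\ge B(t_1)$ on a right neighborhood of $t_1$, and we take any regular $t_2<t_1+\eta$ in it. If $p=B(t_1)$ at a point of $\gamma_{t_2}$, the strong maximum principle for $\Div(|u|^{-2}\nabla p)=0$ makes $p$ constant near $\gamma_{t_2}$. Then $\theta$ is constant along a closed streamline, which is impossible. So \eqref{eq:sep} holds with $\sigma$ just below $B(t_1)$.

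The part of the segment around $x$ on which $h<t_2$ cuts the disk $\{h<t_2\}$ of the sphere in two. The connected set $\{h<t_1\}$ lies in one half. Let $D$ be the other half, so that $t_1\le h\le t_2$ on $\overline D$. The boundary of $D$ consists of an arc of $\gamma_{t_2}$ and a segment, which meet at two almost right angles. By the theorem on turning tangents, $\int_{\partial D}d\theta=\pi$. Let $G$ increase from $0$ to $1$ in a small neighborhood of $\sigma$. Then $G(p)-1$ vanishes near $\Sigma\cap\overline D$ and equals $-1$ on $\partial D$. Therefore
\[
0\le\int_DdG(p)\wedge d\theta=-\int_{\partial D}d\theta=-\pi ,
\]
a contradiction.
\end{proof}

If the conclusion of the lemma holds for all $t_1$ in an interval, we say that this interval has \emph{no valleys}. By Corollary \ref{cor:flux}\,ii), applied to $t_1$ and $t^*$, the interval $(0,t_\eps)$ has no valleys. Since $p\le b$, the lemma also applies at every point to the right of which $B$ decreases.

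\begin{lemma}\label{lem:div}
Suppose that $(0,t')$ has no valleys and that $B\ge\sigma$ on it, where $0\le\sigma\le\Lambda$. For $\zeta>0$ put $\psi=(g_\sigma-\zeta)_+$ and $n=\nabla h/|\nabla h|$. Then in $\{0<h<t'\}$
\[
\Div(\psi n)\le k,\qquad\text{where }k\ge0\text{ and }\|k\|_{L^2}^2\le K\Lambda\log(2+\Lambda/\zeta^2).
\]
\end{lemma}

\begin{proof}
We have $|u|\ge g_\sigma$, so $\psi$ vanishes near $\Sigma$. Elsewhere write $h=\varphi(\tilde H)$. The function $\varphi$ has slopes $\pm1$ and no local minima, so it is concave. Since $n=\varphi'(\tilde H)\nabla\tilde H/|\nabla\tilde H|$, the singular part of $\Div(\psi n)$ is nonpositive. By \eqref{eq:CR}, the remaining part is at most
\[
|\nabla\psi|+\psi|\nabla\theta|\le k:=2g_\sigma^{-1}|\nabla p|\,\mathbf 1_{\{g_\sigma>\zeta\}} .
\]
Finally, $\int k^2dx\le K\Lambda\int\Phi(\tau)(\sigma-\tau)^{-1}d\tau$, where the integral is over $-2\Lambda<\tau<\sigma-\zeta^2/2$.
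\end{proof}

From now on we fix $s$ and an edge with $t_0>0$. The term $\frac\eps2B'^2$ in $A_\eps$ need not be small at $t_\eps$, so we select a better level nearby.

\begin{lemma}\label{lem:ref}
There are regular levels $t'_\eps\to t_0$ of bounded length and numbers $\beta_\eps\in[0,s]$ with the following properties. On an interval $(0,t''_\eps)$ containing $t_\eps'$ there are no valleys and $B\ge\beta_\eps$. Moreover,
\[
B(t_\eps')=\beta_\eps+o(1),\qquad \cc_\eps(t_\eps')=A(t_0)+\beta_\eps T(t_0)+o(1).
\]
\end{lemma}

\begin{proof}
In this proof constants may depend on $\Lambda$ and $t_0$. By \eqref{eq:semi}, $B''\le O(1/\eps)$ near $t_0$. Let $t''$ be the first point $t\ge t_\eps$ at which the left derivative of $B$ is at least $-\eps^{-1/4}$, and put $\beta_\eps=B(t'')$. On $[t_\eps,t'']$ the function $B$ decreases, and $t''-t_\eps\le\Lambda\eps^{1/4}$. So $(0,t'')$ has no valleys, and $B\ge\beta_\eps$ on it.

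The bound on $B''$ gives $B'\ge-O(\eps^{-1/4})$ on $(t''-2\eps^{3/4},t'')$. Hence $0\le B-\beta_\eps\le O(\eps^{1/2})$ there. Using the bound on $B''$ again, we get $|B'|=O(\eps^{-1/4})$ on $I=(t''-\eps^{3/4},t'')$. Thus $\eps B'^2\to0$ on $I$, and \eqref{eq:semi} gives $\nu_\eps(I)=O(|I|)$. As $u$ is bounded, the mean length of the levels over $I$ is bounded. We choose $t_\eps'\in I$ accordingly.
\end{proof}

We return to the limit map $\Pi$. Put
\[
Z=\{h=t_0\},\qquad Z^-=\partial\{h<t_0\},\qquad M^+=\overline{\{h>t_0\}},\qquad L_\eta=\{t_0-\eta<h<t_0\},
\]
where the boundary is taken in $M$. The set $Z$ has zero area. Hence $M$ is the union of $M^+$ and $\overline{\{h<t_0\}}$, and the intersection $Z^-\cap M^+$ of these two sets is nonempty. The set $Z^-=\bigcap_\eta\overline{L_\eta}$ is a continuum.

Let $\lambda$ be a weak limit of the measures $\eta^{-1}|u|\mathbf 1_{L_\eta}dx$ along a sequence $\eta\to0$. By the coarea formula it is a limit of averaged length measures of streamlines. It is supported in $Z^-$, and its mass is at most $K\Lambda^{1/2}T(t_0)$. Any neighborhood of a point of $Z^-$ meets all levels $\gamma_t$ with $t<t_0$ close to $t_0$. By \eqref{eq:diam}, a small closed disk of radius $r$ around this point therefore has $\lambda$-measure at least $r$. By the Vitali covering lemma,
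\begin{equation}\label{eq:support}
\text{every continuum in $Z^-$ other than a point has positive $\lambda$-measure.}
\end{equation}

We may assume that $\beta_\eps\to\beta\le s$. For $\sigma=s$ or $\sigma=\beta$, put
\begin{equation}\label{eq:xi}
\psi=(g_\sigma-\zeta)_+,\qquad \xi=\psi\,n\,\mathbf 1_{\{0<h<t_0\}} .
\end{equation}
The field $\xi$ is the almost everywhere limit in $\{h>0\}$ of the fields of Lemma \ref{lem:div}, taken with $(\sigma,t')=(s,t_\eps)$ or $(\beta_\eps,t_\eps')$ and extended by zero to $\{h_\eps\ge t'\}$. This extension only decreases the divergence. Hence $\Div\xi\le k$ in $\{h>0\}$, for a function $k$ with the same $L^2$ bound. In particular, $\Div\xi$ is a locally finite measure there.

Testing with functions of $h$, we find that for smooth $\chi$ and almost every $t<t_0$
\begin{equation}\label{eq:gauss}
\int_{\gamma_t}\chi\psi\,dl=-\Div(\chi\xi)\big(\{t<h\le t_0\}\big).
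\end{equation}
The right-hand side has a limit as $t\uparrow t_0$. This has three consequences. First, the restriction of $\Div\xi$ to $Z$ equals $-\psi\lambda$. Second, in the open set $\{p<s\}$ the length measures of $\gamma_t$ converge weakly to $\lambda$ as $t\uparrow t_0$ outside a null set. Third, for almost every $t<t_0$
\begin{equation}\label{eq:monotone}
\int_{\gamma_t}g_s\,dl\ \ge\ \int g_s\,d\lambda-\zeta\,\lambda(Z)-\int_{W(s)}k\,dx .
\end{equation}

\subsection{The outermost streamline of a jet}

In this subsection $A$ and $T$ stand for $A(t_0)$ and $T(t_0)$.

\begin{proposition}\label{prop:edge}
One has $\int g_s\,d\lambda\ge A+sT$.
\end{proposition}

If $B$ were continuous and equal to $s$ at $t_0$, both sides would equal the circulation. The issue is that $B$ may jump across the value $s$. We first prove the inequality at the lower value $\beta$, and then use minimality to carry it across the jump.

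\begin{lemma}\label{lem:Y}
There is a continuum $Y$ with $Z^-\cap M^+\subset Y\subset Z$ such that $p\le\beta$ on $Y$ and $\int_Yg_\beta\,d\lambda\ge A+\beta T$.
\end{lemma}

\begin{proof}
Let $Y$ be a Hausdorff limit of the curves $\{h_\eps=t_\eps'\}$. The two inclusions follow from the uniform convergence of $h_\eps$. These curves cross all small circles around a point of $Y$, and $p_\eps\le\beta+o(1)$ on them. As $p_\eps\to p$ uniformly on almost every such circle and $p$ is continuous, $p\le\beta$ on $Y$.

Take $\sigma=\beta$ in \eqref{eq:xi}. Cutting off the approximating field at the regular level $t_\eps'$ adds to its divergence the measure $-\psi_\eps\,dl$ on this level. There $\psi_\eps\ge|u_\eps|-\zeta-o(1)$. By Lemma \ref{lem:ref}, a weak limit $m$ of the measures $\psi_\eps\,dl$ is supported in $Y$ and has mass at least $A+\beta T-O(\zeta)$. In the limit $\Div\xi\le k-m$. Restricting this inequality to $Z$ gives $\psi\lambda\ge m$. Now let $\zeta\to0$.
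\end{proof}

The number $A=\cc-BT$ is the action $\int(\frac12|u|^2-p)\,d(\text{time})$ of a fluid particle over one period. The next statement is an analogue of the Weierstrass condition. It says that the action cannot be lowered by omitting parts of the streamline and traversing the rest with another speed $1/j$ in the same time.

\begin{proposition}\label{prop:W}
Let $Q$ be a closed connected set with $M^+\subset Q\subset\{h\ge t_0\}$, and suppose that $p<s$ on $Q^-=Q\cap Z^-$. If $j$ is a positive continuous function with $\int_{Q^-}j\,d\lambda=T$, then
\[
\int_{Q^-}\Big(\frac1{2j}-pj\Big)d\lambda\ge A .
\]
\end{proposition}

We prove it in Appendix A by constructing a competitor for $J_0$.

\begin{proof}[Proof of Proposition \ref{prop:edge}]
For $\sigma\ge\beta$, let $Q_\sigma$ be the union of $M^+$ and the component of $Z\cap\{p\le\sigma\}$ that contains $Y$. It is closed and connected, and $p\le\sigma$ on $Q_\sigma^-$. Put
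\[
F(\sigma)=\int_{Q_\sigma^-}g_\sigma\,d\lambda-A-\sigma T,\qquad \sigma_1=\min\Big(s,\ \max\big(\beta,\max_{Z^-}p\big)\Big).
\]
By Lemma \ref{lem:Y}, $F(\beta)\ge0$. The function $F(\sigma)+\sigma T$ is nondecreasing, and by Fatou's lemma
\begin{equation}\label{eq:Fprime}
F'(\sigma)\ge\int_{Q_\sigma^-}g_\sigma^{-1}d\lambda-T\qquad\text{almost everywhere.}
\end{equation}

Let $\beta<\sigma<\sigma_1$, and suppose that the right-hand side of \eqref{eq:Fprime} is nonpositive. The continuum $Z^-$ meets $Y$ and contains points with $p>\sigma$. So $Q_\sigma^-$ contains a continuum joining $Y$ to $\{p=\sigma\}$. By \eqref{eq:support}, the set $Q_\sigma^-\cap\{p>\sigma-\zeta\}$ has positive measure for each $\zeta>0$. Choose $j_1\ge0$ vanishing outside this set so that $j=1/g_\sigma+j_1$ has integral $T$ over $Q_\sigma^-$. Proposition \ref{prop:W} extends to this $j$ by approximation in $L^1(\lambda)$. Since
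\[
\frac1{2j}+(\sigma-p)j\le g_\sigma+\zeta j_1 ,
\]
it gives $F(\sigma)\ge-\zeta T$. Hence $F(\sigma)\ge0$.

Thus $F'>0$ almost everywhere on the part of $(\beta,\sigma_1)$ where $F<0$. The singular part of the derivative of $F$ is nonnegative. Therefore $F$ cannot become negative, and $F(\sigma_1)\ge0$.

It remains to show that $\sigma_1=s$. For every $\sigma$ we have the identity
\begin{equation}\label{eq:square}
|u|^2-b+\sigma-|u|g_\sigma=\tfrac12(|u|-g_\sigma)^2-(p-\sigma)_+ .
\end{equation}
If $\sigma_1<s$, then $p\le\sigma_1$ on $Z^-$, while $b\ge s$ on $L_\eta$. So for $\sigma=\sigma_1$ and small $\eta$, the right-hand side is bounded from below on $L_\eta$ by a positive constant. Integrating over $L_\eta$, dividing by $\eta$ and letting $\eta\to0$, we get $A+\sigma_1T-\int g_{\sigma_1}d\lambda>0$. This contradicts $F(\sigma_1)\ge0$.
\end{proof}

\subsection{Decay of the width}

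\begin{proof}[Proof of Proposition \ref{prop:key}]
Write $\delta=\delta(s)$ and $W=W(s)$. We may assume that $\delta>0$. On $(0,t_0)$ we have $(A+sT)'=-(B-s)T'\ge0$ by \eqref{eq:T}. Proposition \ref{prop:edge} and \eqref{eq:monotone} now give, for almost every $t<t_0$,
\[
A(t)+sT(t)-\int_{\gamma_t}g_s\,dl\ \le\ K\zeta\Lambda^{1/2}T(t_0)+K\big(|W|\,\Lambda\log(2+\Lambda/\zeta^2)\big)^{1/2}.
\]
Integrate over $(0,t_0)$ and sum over the three edges. Take $\zeta=\delta$, and use that $t_0T(t_0)\le|W|\le K\delta\log(1/\delta)$ and $\Lambda\le K/\delta$. By the coarea formula,
\begin{equation}\label{eq:upper}
\int_W\big(|u|^2-b+s-|u|g_s\big)\,dx\le K\Lambda^{1/2}\delta^{5/4}.
\end{equation}

On $\{p\ge s\}$ the integrand equals $\frac12|u|^2-p+s$. Apply Corollary \ref{cor:flux}\,iii) to $\Pi_\eps$ and the region bounded by the three levels $t^*$. In this region the set $\{p_\eps>s\}$ lies over the intervals $[0,t_\eps]$. Since $u=0$ almost everywhere on the fibers over $v$ and $t_0$, in the limit we get
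\[
\int_{W\cap\{p\ge s\}}\big(\tfrac12|u|^2-p+s\big)\,dx\ge0 .
\]
Together with \eqref{eq:upper} and \eqref{eq:square} this yields
\begin{equation}\label{eq:upper2}
\int_{W\cap\{p<s\}}(|u|-g_s)^2dx\le K\Lambda^{1/2}\delta^{5/4}.
\end{equation}

We claim that each level $\gamma_t\subset W$ has length at least $1/K$ in $\{p<\Lambda/4\}$. Let $R$ be the preimage of the open $d/4$-neighborhood of $v$. By \eqref{eq:outside}, $p\le\Lambda/8$ on $\partial R$. So on each line that meets $R\cap\{p\ge\Lambda/4\}$, the pressure passes through the whole interval $(\Lambda/8,\Lambda/4)$ inside $R$. The integral of $|\nabla p|$ over $\{\Lambda/8<p<\Lambda/4\}$ is at most $K\Lambda^{1/2}$. Hence both coordinate projections of $R\cap\{p\ge\Lambda/4\}$ have measure at most $K\Lambda^{-1/2}$. The claim follows from \eqref{eq:diam}.

By the claim and the coarea formula, the set $W(s')\cap\{p<s\}$ has area at least $\delta(s')/(K\Lambda^{1/2})$. On this set
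\[
|u|-g_s=\frac{2(b-s)}{|u|+g_s}\ge\frac{s'-s}{K\Lambda^{1/2}} .
\]
Substituting these two bounds into \eqref{eq:upper2} proves the proposition.
\end{proof}

\section{Appendix A: The Weierstrass condition for streamlines}

Here we prove Proposition \ref{prop:W}. We modify $h$ in the thin layer $L_\eta$, so that a fraction $\alpha$ of its streamlines run along $Q^-$ with speed $1/j$ and the others fill the remaining area. Then we restore monotonicity at a negligible cost.

\begin{proof}[Proof of Proposition \ref{prop:W}]
Choose $s_*<s$ and a closed neighborhood of $Q^-$ on which $p<s_*$. We use three small parameters $\alpha,\rho,\eta$. The positive constants $c,C$ do not depend on them. By $o(1)$ we denote quantities that tend to zero as first $\eta\to0$ and then $\rho\to0$, with $\alpha$ fixed.

\smallskip
\emph{Step 1: a partition.} Take a square grid of mesh $\rho$ whose lines have $\lambda$-measure zero. Mollify the indicator functions of the closed squares that meet $Q^-$. We get smooth functions $\chi_i\ge0$ with $\sum\chi_i\le1$ and with equality on $Q^-$. The mollification can be so fine that the closure of the set where some $\chi_i$ differs from $0$ and $1$ has $\lambda$-measure less than $\rho$. We call this the \emph{transition set}.

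Put $l_i=\int\chi_i\,d\lambda$. Discard the functions with $l_i=0$; they vanish on $Z^-=\supp\lambda$. Number the others by $i\ge1$, let $O$ be the union of their supports, and put $\chi_0=1-\sum_{i\ge1}\chi_i$. Then $\chi_0=0$ on $Q^-$ and $\lambda(O\setminus Q^-)=o(1)$. On $O\cap L_\eta$ we have $|u|^2\ge2(s-s_*)$. So the transition set meets $L_\eta$ in a set of area $o(1)\eta$.

Choose points $x_i\in\supp\chi_i$ and numbers $\tau_i=(1+o(1))\,l_i\,j(x_i)$ with $\sum\tau_i=T(t_0)$. For $t\in I=(t_0-\eta,t_0)$ put $V_i(t)=\sqrt{2(B(t)-p(x_i))}\in[c,C]$. The length measures of $\gamma_t$ converge to $\lambda$ in $\{p<s\}$, and $p$ is continuous. Therefore, uniformly for almost all $t\in I$,
\begin{equation}\label{eq:local}
T_i(t):=\int_{\gamma_t}\frac{\chi_i}{|u|}\,dl=(1+o(1))\frac{l_i}{V_i},\qquad \cc_i(t):=\int_{\gamma_t}\chi_i|u|\,dl=(1+o(1))\,l_iV_i .
\end{equation}

\emph{Step 2: the new function.} Let $\varphi_0$ be the increasing affine map of $I$ onto $(t_0-\eta,t_0-\alpha\eta)$. Define a density $\tilde T_i$ on $I$ by
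\[
\tilde T_i(\varphi_0(t))=\frac{T_i(t)-\alpha\tau_i}{1-\alpha},\qquad \tilde T_i=\tau_i\ \text{ on }(t_0-\alpha\eta,t_0).
\]
It has the same integral as $T_i$, and for small $\alpha$ both densities lie between $cl_i$ and $Cl_i$. Let $\varphi_i\colon I\to I$ be the increasing map that pushes $T_i\,dt$ to $\tilde T_i\,dt$. Then $c\le\varphi_i'\le C$. Also $\varphi_i\ge\varphi_0$, because the mass of $\tilde T_i$ below $\varphi_0(t)$ is less than the mass of $T_i$ below $t$. Extend these maps by the identity below $I$ and by continuity to $t_0$, and put
\[
w=\sum_{i\ge0}\chi_i\,\varphi_i(h)\ \text{ on }\overline{\{h<t_0\}},\qquad w=h\ \text{ on }M^+ .
\]
The two formulas agree on $Z^-\cap M^+\subset Q^-$. So $w$ is Lipschitz, and $w=h$ on $Q$. On $L_\eta$,
\begin{equation}\label{eq:gradw}
\nabla w=\Big(\sum_{i\ge0}\chi_i\,\varphi_i'(h)\Big)\nabla h+o(1),
\end{equation}
since $\sum\nabla\chi_i=0$ and $|\varphi_i(h)-h|\le\eta$.

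The measure $\sum_{i\ge0}(\varphi_i\circ h)_*(\chi_i\mathbf 1_{L_\eta}dx)$ has density $(T(t)-\alpha T(t_0))/(1-\alpha)$ at the point $\varphi_0(t)$, and density $T(t_0)$ on $(t_0-\alpha\eta,t_0)$. Outside the transition set, $w$ coincides with the corresponding $\varphi_i(h)$. Hence
\begin{equation}\label{eq:dist}
\|w_*dx-h_*dx\|=o(1)\eta .
\end{equation}

For the energy, note that $\varphi_i'=T_i/\tilde T_i(\varphi_i)$. By \eqref{eq:local}, $\int_I\varphi_i'^2\cc_i\,dt=(1+o(1))\,l_i^2\int_I\tilde T_i^{-1}dt$. Thus, with sums over $i\ge1$,
\[
\int_{L_\eta}|\nabla w|^2dx=(1-\alpha)^2\int_I\Big(\cc-\sum\cc_i+\sum\frac{l_i^2}{T_i-\alpha\tau_i}\Big)dt+\alpha\eta\sum\frac{l_i^2}{\tau_i}+o(1)\eta .
\]
Here
\[
\frac{l_i^2}{T_i-\alpha\tau_i}=\cc_i+\alpha\tau_iV_i^2+l_i\big(O(\alpha^2)+o(1)\big),\qquad \sum\tau_iV_i^2=2B\,T(t_0)-2\sum\tau_i\,p(x_i).
\]
As $\cc-B\,T(t_0)=A(t_0)+o(1)$ on $I$, we obtain
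\begin{equation}\label{eq:energy}
\frac1{2\eta}\int_M\big(|\nabla w|^2-|\nabla h|^2\big)dx=\alpha\Big[\int_{Q^-}\Big(\frac1{2j}-pj\Big)d\lambda-A(t_0)\Big]+O(\alpha^2)+o(1).
\end{equation}

\emph{Step 3: restoring monotonicity.} We cut off the new hills of $w$ and then fill the new lakes. Put
\[
w_1(x)=\sup_\gamma\min_\gamma w,\qquad w_2(x)=\inf_\gamma\max_\gamma w_1 ,
\]
where $\gamma$ runs over the continua joining $x$ to $Q$ in the first formula, and to $\{h\le t_0-\eta\}$ in the second. These functions are continuous and equal $h$ on $Q\cup\{h\le t_0-\eta\}$. The function $w_1$ is locally constant where $w_1<w$, and $w_2$ is locally constant where $w_2>w_1$. So both are Lipschitz, and $\nabla w_2=0$ almost everywhere on the set
\[
\Omega=\{w_2\ne w\}\subset(L_\eta\cup Z^-)\setminus Q .
\]

By construction the sets $\{w_1\ge t\}$ and $\{w_2\le t\}$ are connected. The set $\{w_2\ge t\}$ is the union of $\{w_1\ge t\}$ and some components of its complement, so it is connected too. Since the sphere is unicoherent, the levels of $w_2$ are connected. Replacing $h$ by $w_2$ therefore defines an admissible map $\tilde\Pi$.

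For $t\le t_0$ the sets $\{h\ge t\}$ are connected and contain $Q$. As $\varphi_i\ge\varphi_0$, it follows that $w_1\ge\varphi_0(\min(h,t_0))$. Consequently
\begin{equation}\label{eq:far}
w_1=w=\varphi_0(h)\quad\text{on }\overline{\{h<t_0\}}\setminus O .
\end{equation}

\emph{Step 4: the area of $\Omega$ is $o(1)\eta$.} Take the field $\xi$ from \eqref{eq:xi} with $\sigma=s$ and with $\zeta$ so small that $\psi\ge c$ on $\{p\le s_*\}$. Test $\Div\xi$ with the function $w-w_2$, which is bounded by $\eta$. By \eqref{eq:gradw},
\[
c\,|\Omega\cap\{p\le s_*\}|-o(1)\eta\le\int_\Omega\xi\cdot\nabla w\,dx\le\eta\,|\Div\xi|(\Omega),
\]
and
\[
|\Div\xi|(\Omega)\le|\Div\xi|(L_\eta)+C\lambda(O\setminus Q^-)+C\lambda(\Omega\setminus O).
\]
The first two terms are $o(1)$. For the third, let $x\in Z^-\setminus O$, and take a small closed disk around $x$ that misses $O$ and $M^+$. By \eqref{eq:far}, $w_1\le w_1(x)=w(x)$ on this disk. For small $\eta$ the disk meets $\{h\le t_0-\eta\}$, and then $x\notin\Omega$. By dominated convergence the third term is also $o(1)$. Hence $|\Omega\cap\{p\le s_*\}|=o(1)\eta$.

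Now let $x\in\Omega\cap L_\eta$ with $p(x)>s_*$. By \eqref{eq:far}, $\varphi_0(h(x))=w_1(x)<w_2(x)$. For $t\in(w_1(x),w_2(x))$, let $U$ be the component of $\{w_1<t\}$ containing $x$. It misses $\{h\le t_0-\eta\}$, so its area is at most $C\eta$. It meets $O$, because the continuum $\{h\le h(x)\}$ joins $x$ to $\{h\le t_0-\eta\}$, and outside $O$ we have $w_1\le w_1(x)$ on it. Thus $U$ meets all circles of radius less than $c$ around some point of $O$, and these circles lie in $\{p<s_*\}$. Most of them are not contained in $U$, as its area is small. So $\partial U$ has length at least $c/2$ in $\{p<s_*\}$. On $\partial U$ we have $w_1=t<w_2$.

Let $I'$ be the union of the intervals $(w_1(x),w_2(x))$ over all such $x$. Almost everywhere on $\{w_1<w_2\}\setminus\Omega$ the gradient of $w_1$ vanishes. The coarea formula for $w_1$ therefore gives $|I'|\le C|\Omega\cap\{p<s_*\}|=o(1)\eta$. For each of our points $x$, the value $\varphi_0(h(x))$ belongs to $I'$ or is one of the countably many endpoints of its components. Since $h_*dx=T\,dt$ on $I$, these points form a set of area $o(1)\eta$.

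\smallskip
\emph{Step 5: conclusion.} Passing from $w$ to $w_2$ does not increase the energy, and by Step 4 it preserves \eqref{eq:dist}. By \eqref{eq:TV} and the minimality of $\Pi$,
\[
0\le J_0(\tilde\Pi)-J_0(\Pi)\le\frac12\int_M\big(|\nabla w|^2-|\nabla h|^2\big)dx+o(1)\eta .
\]
Substitute \eqref{eq:energy}, divide by $\alpha\eta$, and let $\eta$, $\rho$ and $\alpha$ tend to zero in this order.
\end{proof}

\section{Appendix B: A singular minimizer without saddles}

Fix a smooth even function $0\le\chi\le1$ that vanishes on $[-1,1]$ and equals $1$ for $|x|\ge3/2$. For small $w>0$ put $a(x)=w+\chi(x)$ and $X(x)=\int_0^xa$, and let
\[
H_0(x,y)=1-X(x)^2-\frac{y^2}{a(x)^2},\qquad M_w=\{H_0\ge0\}.
\]
The domain $M_w$ is a dumbbell whose neck $|x|\le1$ has width at most $2w$. The function $H_0$ has a single critical point, a nondegenerate maximum.

\begin{theorem}\label{thm:example}
For small $w$, no function $H\in\overline\orb$ with $E(H)\le E(H_0)$ that has properties ii)--iv) of Theorem \ref{thm:main} is of class $C^1$. In particular, the minimizer of Theorem \ref{thm:main} is not $C^1$, and $E$ has no minimum on $\orb$.
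\end{theorem}

\begin{proof}
In this proof constants do not depend on $w$. The map $(x,y)\mapsto(X,y/a)$ preserves area and sends $M_w$ onto the unit disk. Hence $\Gamma=[0,1]$ and $T\equiv\pi$. We have $|\nabla H_0|\le C/a$, so $E(H_0)\le C/w$. The total curvature $N$ of the boundary is at most $C$.

Suppose that $H$ is $C^1$. By iii), after adding a constant to $p$ we have $B=\cc/\pi$. Thus $B\ge0$ and $\int_0^1B\,dt\le C/w$. By continuity, $p+\frac12|u|^2\ge0$ at every interior point.

By symmetry we may assume that $H=1$ at a point with $x\le0$. Let $m(x)$ be the maximum of $H$ on the vertical cross-section $I_x$. The superlevel sets of $H$ are connected, so for $x\ge0$ this is also the maximum of $H$ to the right of $I_x$. Hence $m$ is nonincreasing on $[0,1]$. The part of $M_w$ to the right of $I_1$ has area more than $\pi/4$, so $m(1)\ge1/4$.

Wherever $m$ is differentiable, $\nabla H=(m'(x),0)$ at the maximum point on $I_x$. Therefore, for a set of $x\in[0,1]$ of measure at least $1/2$, the cross-section $I_x$ contains a point where $|u|\le2$, and so $p\ge-2$. By iv), the set of those $x$ for which $I_x$ also contains a point with $p\le-L$ has measure at most $C(L/w)^{1/2}/(L-2)$. This is less than $1/4$ if $L=C_1/w$ with large $C_1$. So there is a cross-section on which $|\nabla H|^2\le2(B(H)+L)$ almost everywhere. Along it $H$ goes from $0$ to at least $1/4$. By Jensen's inequality,
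\[
2w\ge\int_0^{1/4}\frac{dt}{\sqrt{2(B(t)+L)}}\ge c\sqrt w ,
\]
which is false for small $w$.

Finally, a minimizer on $\orb$ would be the stream function of a smooth steady flow \cite{Arn74,AK}, with $\Delta H=B'(H)$. The Stokes formula then gives $\cc'=TB'$, which is iii). The proof of Proposition \ref{prop:flux} applies to this flow and gives iv). So there is no such minimizer.
\end{proof}

\end{document}
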